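\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\calS}{\mathcal{S}}
\newcommand{\bdy}{\partial}
\newcommand{\ZZ}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\preview}[2]{\medskip\noindent{\bf #1.}~{\em #2}\medskip}

\begin{document}

\title{One stabilization suffices in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in any closed orientable three-manifold, every Heegaard splitting of sufficiently high genus becomes standard after a single stabilization. Thus the Stabilization Conjecture, although false in general, is true above a threshold genus. For irreducible manifolds the threshold is linear in the number of tetrahedra. As an application, a closed hyperbolic three-manifold contains only finitely many counterexamples to the conjecture.
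\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

The subject of this paper is the stabilization problem for the Heegaard splittings of a fixed closed orientable $3$-manifold $M$. Reidemeister and Singer proved that any two splittings of $M$ have a common stabilization. In $S^3$ there is only one splitting of each genus~\cite{Wald68a}; this is the setting in which Minsky, Moriah and Schleimer~\cite{MMS} build their high distance knots. The \emph{Stabilization Conjecture} \cite[Problem~3.89]{Kirby} asserted that every manifold is nearly as simple: two splittings of genera $p\ge q$ should have a common stabilization of genus $p+1$. Definitions are collected in Section~\ref{Sec:Prelim}.

Complicated gluing maps, of the kind that produce high distance, refute the conjecture. Hass, Thompson and Thurston~\cite{HTT}, Bachman~\cite{Bachman} and Johnson~\cite{Johnson10} found pairs of splittings that need arbitrarily many stabilizations. In each of these families, however, the manifold changes along with the number of stabilizations. Once $M$ is fixed, high distance is no longer available: by a theorem of Schleimer~\cite{Schleimer}, all splittings of large enough genus have distance at most two. Even so, $M$ may have irreducible splittings of arbitrarily large genus (see~\cite{MSS}), and the known upper bounds allow these to need a number of stabilizations proportional to their genus. We show that they need only one.

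\preview{Theorem~\ref{Thm:Main}}{For every closed orientable $3$-manifold $M$ there is an integer $g_M$ such that any two Heegaard splittings of $M$, of genera $p\ge q$, have a common stabilization of genus $\max\{p+1,g_M\}$. If $M$ is irreducible and has a triangulation with $t$ tetrahedra, then we may take $g_M=Ct$, where $C$ is a universal constant.}

In particular, the number of stabilizations needed to compare two splittings is bounded in terms of $M$ alone. The counterexamples above show that $g_M$ must depend on $M$. The examples of~\cite{MSS} show that $p+1$ cannot be replaced by $p$. The main step in the proof is the following.

\preview{Theorem~\ref{Thm:Reduce}}{There is a universal constant $C_0$ with the following property. Let $M$ be a closed orientable irreducible $3$-manifold triangulated with $t$ tetrahedra, and let $\Sigma$ be a Heegaard splitting of $M$ of genus $p>C_0t$. Then the result of stabilizing $\Sigma$ once is a stabilization of a splitting of genus less than $p$.}

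Combining this with Li's solution of the Waldhausen conjecture~\cite{Li07} we obtain:

\preview{Corollary~\ref{Cor:Finite}}{In a closed orientable hyperbolic $3$-manifold the Stabilization Conjecture holds for all but finitely many pairs of isotopy classes of Heegaard splittings.}

The conjecture had been verified in special cases, among them Seifert fibered spaces (Schultens~\cite{Schultens96}) and the Casson--Gordon splittings of pretzel knot surgeries (Sedgwick~\cite{Sedgwick}). Rubinstein and Scharlemann~\cite{RS} gave the first linear bound on the genus of a common stabilization, for non-Haken manifolds. The best general bound we know of is Johnson's $\frac32p+2q-1$, in the preprint~\cite{Johnson11}. We use it only for splittings of bounded genus, in passing from Theorem~\ref{Thm:Reduce} to Theorem~\ref{Thm:Main}. Theorem~\ref{Thm:Reduce} and Corollary~\ref{Cor:Finite} do not depend on it. A non-Haken manifold has only finitely many irreducible splittings, by Li~\cite{Li06,Li07}. So for non-Haken manifolds only the linear threshold is new, while for Haken manifolds so is the existence of a threshold.

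Two ideas are borrowed. The use of the $I$-bundle between parallel normal disks to study splittings of high genus comes from Schleimer~\cite{Schleimer}. The sliding argument in Step~3 is a discrete relative of Gaboriau's construction of independent generators for systems of isometries~\cite{Gaboriau}.

\subsection*{Further questions}

Our theorem says nothing new below the threshold. It would be interesting to know whether $g_M$ can be bounded in terms of the Heegaard genus of $M$, or in terms of the volume when $M$ is hyperbolic. We expect the method to apply to knot exteriors and their tunnel systems, but we treat only closed manifolds here.

\section{Preliminaries}
\label{Sec:Prelim}

Throughout, $M$ is closed, connected and orientable. A \emph{compression body} $U$ is a connected orientable manifold built from a product $\bdy_-U\times I$ and some balls by attaching $1$-handles away from $\bdy_-U\times\{0\}$. Here $\bdy_-U$ is a closed surface without sphere components. The rest of the boundary is the connected surface $\bdy_+U$. When $\bdy_-U$ is empty, $U$ is a handlebody. We write $N(\cdot)$ for a closed regular neighborhood.

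\subsection{Stabilization}

A \emph{Heegaard splitting} is a decomposition $M=V\cup_\Sigma W$ into two handlebodies. We usually denote it by $\Sigma$. Splittings are ordered, so isotopies are required to preserve the two sides. To \emph{stabilize} $\Sigma$ is to take its connected sum with the genus one splitting of $S^3$; the result is unique up to isotopy. \emph{A stabilization} of $\Sigma$ is the result of doing this any number of times. We need the following classification; see Scharlemann and Thompson~\cite{ST93}.

\begin{theorem}
\label{Thm:Standard}
Every Heegaard surface of a handlebody is a stabilization of the boundary-parallel one. If $F$ is a closed orientable surface of positive genus, then an unstabilized Heegaard surface of $F\times I$ is either a level surface or two level surfaces joined by a vertical tube. \qed
\end{theorem}

\subsection{Generalized splittings}
\label{Sub:Amalg}

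A \emph{generalized Heegaard splitting} is a closed surface $\calS=\calS^+\sqcup\calS^-$ that cuts $M$ into compression bodies, each labeled \emph{lower} or \emph{upper}. Each component of $\calS^+$, called a \emph{thick surface}, is the positive boundary of one lower and one upper body. Each component of $\calS^-$, called a \emph{thin surface}, lies in the negative boundary of one lower and one upper body. We move \emph{downward} when we cross a thick surface into a lower body, or a thin surface into an upper body. It is required that no closed path meeting $\calS$ always crosses it downward.

To \emph{amalgamate} $\calS$, express each compression body $U$ as a product $\bdy_-U\times I$ and some handlebodies, joined by thin $1$-handles. Now discard the product parts of the lower bodies. Extend each $1$-handle that ended on one of them downward, along the fibers of the successive product parts, until it reaches the non-product part of some lower body. By general position these extensions miss the $1$-handles of the upper bodies. The non-product parts of the lower bodies, together with the extensions, form one handlebody $V$ of a Heegaard splitting. Its isotopy class does not depend on the choices made \cite{Schultens93,Lackenby}. Its genus $p$ satisfies
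\begin{equation}
\label{Eq:Genus}
2-2p=\chi(\calS^+)-\chi(\calS^-).
\end{equation}

\subsection{Normal form}

Fix a triangulation of $M$. A surface is \emph{normal} if it meets each tetrahedron in normal triangles and quadrilaterals. It is \emph{almost normal} if there is a single exceptional piece, which is an octagon or two normal disks joined by an unknotted tube. A Heegaard surface is \emph{strongly irreducible} if it compresses to both sides and every compressing disk on one side meets every compressing disk on the other.

\begin{theorem}
\label{Thm:Normal}
Suppose that $M$ is irreducible and triangulated. Every unstabilized Heegaard splitting of $M$ of genus at least two is the amalgamation of a generalized splitting $\calS$ such that:
\begin{enumerate}
\item each thin surface is incompressible, and each thick surface is a strongly irreducible Heegaard surface of its component of $M$ cut along $\calS^-$;
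\item each thin surface is normal, and each thick surface is normal or almost normal. \qed
\end{enumerate}
\end{theorem}

Part (1) is due to Scharlemann and Thompson~\cite{ST94}; see also~\cite{SSS}. Part (2) is the theorem of Rubinstein~\cite{Rubinstein} and Stocking~\cite{Stocking}. When thin surfaces are present they are normalized first, and then act as barriers for the thick surfaces. For this standard form of the theorem see Lackenby \cite[Section~4]{Lackenby}, who works with ideal triangulations, and Li~\cite{Li11}.

\subsection{Blocks}

An $I$-bundle $A$ has a horizontal boundary $\bdy_hA$ and a vertical boundary $\bdy_vA$. A \emph{block} in a compression body $U$ is an $I$-bundle $A\subset U$, over a compact connected surface, with $A\cap\bdy U=\bdy_hA$. The block is
\begin{itemize}
\item \emph{folded} if $\bdy_hA\subset\bdy_+U$,
\item \emph{inverted} if $\bdy_hA\subset\bdy_-U$, and
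\item \emph{spanning} if $\bdy_hA$ meets both $\bdy_+U$ and $\bdy_-U$.
\end{itemize}
A \emph{thickened} block is a block with a collar attached along its vertical boundary.

\begin{lemma}
\label{Lem:Inverted}
The base of an inverted block is planar.
\end{lemma}

\begin{proof}
If not, the base contains closed curves $z$ and $z'$ that cross exactly once. The $I$-bundle over $z$ is a relative cycle that meets the copy of $z'$ in the middle surface of the block exactly once. This is impossible because $H_2(U,\bdy_-U;\ZZ_2)=0$.
\end{proof}

We call a block \emph{good} if it is spanning and its base has positive genus, or if it is folded and its base has connected boundary and negative Euler characteristic.

\begin{lemma}
\label{Lem:Blocks}
Suppose that $U$ contains finitely many disjoint good blocks. Then $U$ is obtained from the disjoint union of a product $\bdy_-U\times I$, the thickened folded blocks, and some balls, by attaching $1$-handles that miss all of the blocks. The spanning blocks are unions of fibers of the product.
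\end{lemma}

\begin{proof}
We begin with three facts about a good folded block $A$. First, the annulus $\bdy_vA$ is incompressible. A compressing disk would lie outside $A$, and together with the middle surface of $A$ it would form a closed surface meeting a fiber of $A$ once. Close that fiber up by a path in $\bdy_+U$. The resulting loop misses $\bdy_-U$, which carries $H_2(U;\ZZ_2)$, a contradiction. Second, no boundary compression of $\bdy_vA$ lies inside $A$, because the core of $\bdy_vA$ is zero in $H_1(A;\ZZ_2)$. Third, $U$ is neither a ball nor a product. A ball contains no incompressible annulus. In a product $\bdy_vA$ would be boundary-parallel~\cite{Wald68b}, so $A$ would be a solid torus or would contain $\bdy_-U$.

Cutting along disks and using induction, we may assume that no essential disk of $U$ misses all of the blocks. We must then show that $U$ is a ball, a single thickened folded block, or a product in which the blocks are vertical.

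Suppose that a vertical annulus $a$ of a spanning block is compressible. Then one of its boundary circles bounds a disk $E\subset\bdy_-U$. The interior of $E$ misses the blocks, since their bases have positive genus. A parallel copy of the disk $a\cup E$ misses the blocks, so it cuts off a ball, and this ball contains no block. We may therefore enlarge the spanning block by capping off $a$ with a copy of $E\times I$. In this way we arrange that all of the vertical annuli are incompressible.

If $U$ is a ball there are no blocks. If $U$ is a product, then all blocks are spanning and there is a product structure in which they are vertical~\cite{Wald68b}.

Otherwise choose an essential disk $\Delta$ that meets the vertical annuli minimally. The intersection is nonempty: $\Delta$ does not miss the blocks, and it cannot lie inside one. The usual surgeries show that the intersection consists of arcs that are essential in the annuli. None of them lies on a spanning annulus, because $\Delta$ misses $\bdy_-U$. An outermost arc in $\Delta$ thus gives a boundary compression $E$ for the annulus of some folded block $A$. The disk $E$ lies outside $A$ and misses the other blocks. Now $N(A\cup E)$ is a thickening of $A$ whose frontier is a disk missing all of the blocks. That disk cuts off a ball, so $U$ is a thickening of $A$ and contains no other block.
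\end{proof}

\section{High genus}
\label{Sec:HighGenus}

Here is the reduction theorem again.

\begin{theorem}
\label{Thm:Reduce}
There is a universal constant $C_0$ with the following property. Let $M$ be a closed orientable irreducible $3$-manifold triangulated with $t$ tetrahedra, and let $\Sigma$ be a Heegaard splitting of $M$ of genus $p>C_0t$. Then the result of stabilizing $\Sigma$ once is a stabilization of a splitting of genus less than $p$.
\end{theorem}

We may assume that $\Sigma$ is unstabilized, and we let $\calS$ be the generalized splitting given by Theorem~\ref{Thm:Normal}. We write $O(t)$ for any quantity whose absolute value is at most a universal constant times $t$.

The following picture guides the proof. Suppose that four sheets of $\Sigma$ are parallel along a once-punctured torus, and that the three layers between them lie in $V$, $W$ and $V$. Transferring the middle layer from $W$ to $V$ lowers the genus, and the transfer can be carried out after adding one tube. In general we cannot find such a simple configuration, since the parallel sheets may spiral and overlap themselves. We use a more flexible notion instead.

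A \emph{plug} for $\calS$ is a pair $(R,A)$ of submanifolds of $M$ with the following properties.
\begin{enumerate}
\item[$P1$:] $R$ is an $I$-bundle over a connected surface $P$ with connected boundary and $\chi(P)<0$. The surface $\calS$ cuts the fibers of $R$ so as to divide $R$ into one folded block, lying in an upper body, and some number of spanning blocks. Also $\bdy_hR\subset\calS^+$.
\item[$P2$:] $A$ is a disjoint union of good folded blocks in lower bodies. We have $A\cap R=\bdy_hR$, and this surface lies in the interior of $\bdy_hA$.
\item[$P3$:] Every component of $A\cup R$ is a handlebody.
\end{enumerate}
Each spanning block in $P1$ has as its base either $P$ or the orientation double cover of $P$. So all of the blocks in a plug are good.

The proof has four steps.

\subsection*{Step 1} Show that if $\calS$ has a plug, then $\Sigma$ satisfies the conclusion of the theorem.

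\subsection*{Step 2} Show that either $\calS$ has a plug, or all but $O(t)$ of the genus of $\Sigma$ is carried by folded blocks lying between parallel normal disks.

\subsection*{Step 3} Among the regions between parallel normal disks, find a spanning forest that is invariant, with $O(t)$ exceptions, under moving from one sheet to the next.

\subsection*{Step 4} If $p>C_0t$, build a plug in the complement of this forest.

\subsection{Proof of Theorem~\ref{Thm:Reduce}}

We take the steps in order.

\subsection*{Step 1}

Let $(R,A)$ be a plug. In each compression body apply Lemma~\ref{Lem:Blocks} to the blocks of $R$ and $A$. Use the resulting decompositions to amalgamate $\calS$ as in \S\ref{Sub:Amalg}. We obtain a splitting $V\cup W$ isotopic to $\Sigma$.

The extended $1$-handles miss $R$. Indeed, each extension begins outside $R$ and runs downward along fibers of the product parts. It could enter a spanning block of $R$ only from the block of $R$ just above, and the top block of $R$ does not lie in a product part.

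It follows that $V\cap R=\bdy_hR$. Moreover, $V$ is obtained from the thickening of $A$ by adding balls and $1$-handles that miss $R$. So $P3$ implies that
$$V'=V\cup R$$
is a handlebody. Next, $R$ is a good folded block in the handlebody $W$. By Lemma~\ref{Lem:Blocks}, the closure $W'$ of $W-R$ is built from a solid torus, namely the collar on $\bdy_vR$, by adding balls and $1$-handles. It is connected because $\bdy V'$ is, so it is a handlebody. Hence $V'\cup W'$ is a Heegaard splitting $\Sigma'$. Since
$$\chi(V')=\chi(V)+\chi(P)-2\chi(P),$$
the genus of $\Sigma'$ is $p+\chi(P)$, which is less than $p$.

Let $\tau$ be a fiber in the interior of $R$. Set $V''=V\cup N(\tau)$, and let $W''$ be the closure of its complement. The surface $P$ is a disk with bands attached, and the $I$-bundles over these bands are $2$-handles attached to $V''$. Thus $V'$ is obtained from $V''$ by adding $2$-handles. Dually, $W''$ is obtained from $W'$ by adding $1$-handles. So $V''\cup W''$ is a Heegaard splitting $\Sigma''$ of genus $p+1$.

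After a small isotopy $\Sigma''$ is a Heegaard surface of the handlebody $V'$. After a different small isotopy it is a Heegaard surface of the handlebody $W$. By Theorem~\ref{Thm:Standard}, it is a stabilization both of $\Sigma'$ and of $\Sigma$. This completes Step~1.

\subsection*{Step 2}

By Kneser--Haken finiteness (see~\cite{Jaco}), the thin surfaces fall into $O(t)$ parallelism classes. Suppose first that some class has at least five members. Then four consecutive components of $M$ cut along $\calS^-$ are products $F\times I$. By Theorem~\ref{Thm:Standard}, the thick surface in each of them consists of two level surfaces joined by a vertical tube. The region between these two level surfaces, with the tube removed, is a handlebody. These handlebodies are alternately lower and upper, so three consecutive ones are lower, upper and lower.

Choose a once-punctured torus $P\subset F$ that misses the tubes. Let $A$ consist of the two blocks over a neighborhood of $P$ in the two lower handlebodies. Let $R$ be the product over $P$ lying between them. Then $(R,A)$ is a plug.

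We may therefore assume that there are $O(t)$ thin surfaces. Hence there are $O(t)$ thick surfaces and $O(t)$ almost normal pieces.

Cut the simplices of the triangulation along $\calS$. The following pieces are called \emph{gaps}.
\begin{itemize}
\item A \emph{$0$-gap} is a segment of an edge with both ends on $\calS$.
\item A \emph{$1$-gap} is a rectangle in a triangle, between two parallel normal arcs.
\item A \emph{$2$-gap} is a product region in a tetrahedron, between two parallel normal triangles or quadrilaterals.
\end{itemize}
Each gap is the product of a cell with $I$, and has two \emph{sides} lying in $\calS$. Two gaps of the same dimension are \emph{neighbors} if they share a side. A $1$-gap is \emph{ordinary} if it lies on a $2$-gap in both adjacent tetrahedra, and is \emph{exceptional} otherwise.

In $M$ cut along $\calS$, a regular neighborhood of the union of the gaps is an $I$-bundle over a compact surface $B$. The $0$-gaps and $1$-gaps are the vertices and edges of a graph $\Lambda\subset B$. The surface $B$ is $N(\Lambda)$ with one disk attached for each $2$-gap. Let $\overline B$ be the closed surface obtained by capping off $\bdy B$ with disks. Then $\Lambda$ is the one-skeleton of a cell decomposition of $\overline B$.

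A triangle contains at most three types of normal arc, and a tetrahedron contains at most five types of normal disk. Each almost normal piece has at most eight boundary arcs and disturbs a bounded number of regions. Consequently:
\begin{itemize}
\item all but $O(t)$ of the points, arcs and pieces in which $\calS$ meets the simplices have a gap on both sides;
\item there are $O(t)$ exceptional $1$-gaps;
\item $B$ has $O(t)$ boundary circles.
\end{itemize}

Each component of $B$ is the base of a block. So we may speak of folded, inverted and spanning gaps. A folded gap is a \emph{maximum} if it lies in an upper body and a \emph{minimum} if it lies in a lower body. Let $X\subset B$ be the union of the components made of maxima. Let $J\subset B$ be the union of the inverted components that lie in upper bodies. By Lemma~\ref{Lem:Inverted}, and because $\calS$ contains no spheres, the components of $J$ are planar with nonempty boundary. Thus $\chi(J)=O(t)$.

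Each point, arc or piece of $\calS$ faces an upper body in exactly one direction. With $O(t)$ exceptions it faces a gap there. A maximum has two sides in $\calS^+$, a spanning gap has one side in each of $\calS^+$ and $\calS^-$, and an inverted gap has two sides in $\calS^-$. Counting cells in~\eqref{Eq:Genus} gives
$$2-2p=2\chi(X)-2\chi(J)+O(t).$$
So the capped-off surface $\overline X\subset\overline B$ satisfies
\begin{equation}
\label{Eq:Max}
\chi(\overline X)=-p+O(t).
\end{equation}

\subsection*{Step 3}

Let $\Lambda^*$ be the graph whose vertices are the $2$-gaps and whose edges are the ordinary $1$-gaps. It is a subgraph of the dual of $\Lambda$ in $\overline B$. By an \emph{interval} we mean a sequence of $1$-gaps, each a neighbor of the next. The edges of $\Lambda^*$ fall into $O(t)$ maximal intervals.

\begin{lemma}
\label{Lem:Forest}
The graph $\Lambda^*$ has a spanning forest $T$, with one tree in each component, whose edges form $O(t)$ intervals.
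\end{lemma}

\begin{proof}
Start with $T=\Lambda^*$. We show that if $T$ contains a cycle, then it contains a cycle through an edge at the end of one of its maximal intervals. Deleting this edge does not disconnect any component and does not increase the number of intervals. The lemma then follows by repeating the deletion.

Let $\gamma$ be an embedded cycle in $T$. Choose a side of one of its edges and transport this choice around $\gamma$, going around twice if necessary. This gives a closed walk $\gamma_0$ whose edges have consistently chosen sides. Each pair (edge, side) occurs in $\gamma_0$ at most once.

Suppose that $\gamma_j$ has been defined, and that each of its edges has a neighbor in $T$ across its chosen side. These neighbors are ordinary, so they are joined up by the $2$-gaps neighboring the vertices of $\gamma_j$. Hence they form a closed walk $\gamma_{j+1}$ in $T$. For its edges we choose the sides facing away from $\gamma_j$. Each edge moves monotonically along a finite interval. So we eventually reach a walk $\gamma_j$ containing an edge $e$ that has no neighbor in $T$ across its chosen side. This edge is at the end of a maximal interval.

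If $j=0$, then $e$ lies on $\gamma$. Suppose that $j>0$. Every occurrence of $e$ in $\gamma_j$ has arrived from the only neighbor that $e$ has in $T$. Tracing back $j$ steps, all of these occurrences come from the same pair (edge, side) of $\gamma_0$. Thus the closed walk $\gamma_j$ passes over $e$ exactly once, and so $e$ lies on a cycle.
\end{proof}

We record one consequence. Add to $T$ the caps of $\overline B$, as vertices, and the exceptional $1$-gaps, as edges. The result is a spanning subgraph of the dual of $\Lambda$ that is connected in each component of $\overline B$. Therefore:

\medskip
\noindent$(\ast)$ \emph{If $Y$ is a subgraph of $\Lambda$ whose edges are ordinary and not in $T$, then $Y$ does not separate any component of $B$.}

\subsection*{Step 4}

Each maximum of dimension $0$ or $1$ has a \emph{column}, defined as follows. Starting at the maximum, move from neighbor to neighbor in both directions, continuing through spanning gaps. Stop on reaching a gap that is not spanning, or when there is no further neighbor. The column consists of all the gaps visited. The motion is always downward, so a non-spanning gap at the end of a column is either a minimum or inverted. A spanning gap lies in at most one column, and any gap lies in at most two.

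Call an edge of $\Lambda\cap X$ \emph{bad} if its column
\begin{itemize}
\item stops for lack of a neighbor, or
\item contains an exceptional gap, or
\item contains both a gap in $T$ and a gap not in $T$.
\end{itemize}
By Step~2 and Lemma~\ref{Lem:Forest}, the number $k$ of bad edges is $O(t)$.

Let $G_0$ consist of all the vertices of $\Lambda\cap X$, together with those edges that are neither bad nor in $T$. Let $G_0^*\subset\overline X$ be the complementary dual graph. It contains all of the dual vertices, and the duals of the edges not in $G_0$. Then $\overline X$ is the union of $N(G_0)$ and $N(G_0^*)$, glued along their boundaries.

Since $T$ is a forest, the first Betti number $k'$ of $G_0^*$ is at most $k$. If $G_0^*$ has $c$ components, then $\chi(G_0^*)=c-k'$ and $N(G_0^*)$ has at most $c+k'$ boundary circles. So the closed surface obtained by capping off $N(G_0)$ has Euler characteristic at most
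$$\chi(\overline X)-(c-k')+(c+k')\le\chi(\overline X)+2k.$$
By~\eqref{Eq:Max} this is negative when $p>C_0t$, for a suitable universal constant $C_0$.

Choose a component of $G_0$ whose capped-off neighborhood has negative Euler characteristic. As long as the neighborhood has more than one boundary circle, delete an edge that runs between two different boundary circles. This keeps the graph connected and does not change the capped-off surface. We end with a connected graph $G$ such that $P=N(G)$ has connected boundary and $\chi(P)<0$.

The column of an edge of $G$ meets the one-skeleton of the triangulation in the columns of the two endpoints of that edge. So the columns of the vertices and edges of $G$, with their end gaps omitted, fit together into an embedded $I$-bundle over $G$. Thicken it to an $I$-bundle $R$ over $P$.

Each component of $\bdy_hR$ is a copy of $P$ or of its orientation double cover, and so has positive genus. By Lemma~\ref{Lem:Inverted}, it cannot lie on an inverted block. Hence all of the end gaps are minima, and $R$ satisfies $P1$.

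Let $Y\subset\Lambda$ be the graph formed by these end gaps. Take $N(Y)$ wide enough that the horizontal boundary of the bundle over it contains $\bdy_hR$ in its interior. No edge of $G$ is bad or in $T$, so the edges of $Y$ are ordinary and not in $T$. By $(\ast)$, the complement of $N(Y)$ in each component of $B$ is connected.

If a component of $N(Y)$ has two distinct boundary circles, join them by a band in this complement. The complement stays connected, so we may repeat the operation. We obtain a surface $D\subset B$, made of $N(Y)$ and some bands, each of whose components has connected boundary. Let $A$ be the $I$-bundle over $D$. Every component of $\bdy_hR$ has positive genus, and every component of $A$ meets $\bdy_hR$. So no component of $D$ is a disk or a M\"obius band. Thus $A$ satisfies $P2$.

It remains to check $P3$. Place $Y$ in the middle surface of $A$. Let $Z$ be the $2$-complex obtained from $Y$ by adding, for each vertex and each edge of $G$, the part of its column that lies between the middles of its two end gaps. Then $A\cup R$ is a regular neighborhood of $Z$ with $1$-handles attached, one for each band of $D$.

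The $2$-cells of $Z$ are rectangles, one for each edge of $G$. Each lies in a triangle of the triangulation, between two parallel normal arcs that are edges of $Y$. The rectangles at a given corner of a given triangle are linearly ordered and have disjoint interiors. The one nearest to the corner has a side in $Y$ that lies on no other rectangle, so it can be collapsed from that side. Repeating this, we collapse $Z$ to a graph. Hence every component of $A\cup R$ is a handlebody.

So $(R,A)$ is a plug, and Step~1 finishes the proof of Theorem~\ref{Thm:Reduce}. \qed

\section{Stabilizing once}
\label{Sec:Once}

The extra handle in Theorem~\ref{Thm:Reduce} can be used again and again.

\begin{lemma}
\label{Lem:Descend}
For every closed orientable $M$ there is an integer $g_0$ with the following property. If $\Sigma$ is a splitting of $M$ of genus $p>g_0$, then the result of stabilizing $\Sigma$ once is a stabilization of a splitting of genus at most $g_0$. If $M$ is irreducible and triangulated with $t$ tetrahedra, then $g_0=O(t)$.
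\end{lemma}

\begin{proof}
We first find $g_0$ such that the conclusion of Theorem~\ref{Thm:Reduce} holds whenever $p>g_0$. If $M$ is irreducible, take $g_0=\lceil C_0t\rceil$. If $M=S^2\times S^1$, take $g_0=1$, since all splittings of higher genus are stabilized~\cite{Wald68a}. In general let $g_0$ be the sum of these numbers over the prime summands of $M$. By Haken's lemma~\cite{Haken}, $\Sigma$ is a connected sum of splittings of the prime summands. If $p>g_0$, then one of these exceeds its own threshold, and we perform the stabilization in that summand.

Now induct on $p$. The single stabilization $\Sigma''$ of $\Sigma$ is a stabilization of some $\Sigma'$ of genus $p'<p$. If $p'\le g_0$ we are done. Otherwise, by the uniqueness of stabilization, $\Sigma''$ is a stabilization of the single stabilization of $\Sigma'$. The inductive hypothesis applies to $\Sigma'$.
\end{proof}

For splittings of bounded genus we use a theorem of Johnson~\cite{Johnson11}.

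\begin{theorem}
\label{Thm:Johnson}
Any two Heegaard surfaces in $M$, of genera $p\ge q$ with $p\geq 1$, have a common stabilization of genus at most $\frac32p+2q-1$. \qed
\end{theorem}

We need this only as a statement about unordered surfaces, and only with the weaker bound $2p+2q$. We can now prove the main theorem.

\begin{theorem}
\label{Thm:Main}
For every closed orientable $3$-manifold $M$ there is an integer $g_M$ such that any two Heegaard splittings of $M$, of genera $p\ge q$, have a common stabilization of genus $\max\{p+1,g_M\}$. If $M$ is irreducible and has a triangulation with $t$ tetrahedra, then we may take $g_M=Ct$, where $C$ is a universal constant.
\end{theorem}

\begin{proof}
Let $V_0\cup_{\Sigma_0}W_0$ be the splitting given by the dual one-skeleton of a triangulation with $t$ tetrahedra. It has genus $t+1$. Take $g_0\ge t+1$ as in Lemma~\ref{Lem:Descend}, and set $g_M=4g_0$. Call the stabilizations of $\Sigma_0$ \emph{standard}.

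Join two parallel copies of $\Sigma_0$ by a vertical tube. The resulting surface is a Heegaard surface for the complement of a spine of $V_0$, and also for the complement of a spine of $W_0$. Both spines lie on the same side of it. By Theorem~\ref{Thm:Standard}, it is a stabilization of both $V_0\cup W_0$ and $W_0\cup V_0$. So in genus $2t+2$ and above, the standard splitting is isotopic to its reverse.

Theorem~\ref{Thm:Johnson} now shows that every splitting of genus at most $g_0$ is standard once it has been stabilized to genus $g_M$ or more. By Lemma~\ref{Lem:Descend}, a splitting of genus $p>g_0$ is therefore standard once it has been stabilized to genus $\max\{p+1,g_M\}$ or more. Thus both of the given splittings become the standard splitting of genus $\max\{p+1,g_M\}$. If $M$ is irreducible, then $g_M=O(t)$.
\end{proof}

\begin{corollary}
\label{Cor:Finite}
In a closed orientable hyperbolic $3$-manifold the Stabilization Conjecture holds for all but finitely many pairs of isotopy classes of Heegaard splittings.
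\end{corollary}

\begin{proof}
Li~\cite{Li07} proved that such a manifold has only finitely many splittings of each genus, up to isotopy. By the Reidemeister--Singer theorem, the splittings of genus at most $g_0$ therefore have a single common stabilization, of some genus $n>g_0$. By Lemma~\ref{Lem:Descend}, the conjecture holds for every pair whose larger genus is at least $n$. Only finitely many pairs remain.
\end{proof}

\end{document}
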